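# Sharp convergence rates for fully nonlinear elliptic equations with oscillating Dirichlet data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove convergence rates for the periodic homogenization of convex or concave fully nonlinear elliptic equations in uniformly convex domains, when both the operator and the Dirichlet data oscillate. For linear operators, and for smooth operators in the scaling of Kim and Lee, the optimal interior exponent is $1/2$ in the plane and $1$ in higher dimensions. For Bellman operators we obtain the exponent $\min(\beta/2,2/3)$, where $-\beta$ is the homogeneity of the singular half-space solution of the effective equation. This is optimal in the plane, and in every dimension $d$ once the ellipticity ratio is at least $3(d-1)/4$. For non-oscillating data we prove the optimal rate $O(\varepsilon)$, with no differentiability assumption on the operator.

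## 1. Introduction

Let $d\ge2$, let $\Omega\subset\mathbb R^d$ be smooth, bounded and uniformly convex, and let $g\in C^\infty(\partial\Omega\times\mathbb T^d)$. We study

$$F(\varepsilon^2D^2u^\varepsilon,x/\varepsilon)=0\ \text{ in }\Omega,\qquad u^\varepsilon=g(x,x/\varepsilon)\ \text{ on }\partial\Omega. \tag{1.1}$$

Let $\mathcal P^+(M)=\sup\{A:M\mid\lambda I\le A\le\Lambda I\}$ be Pucci's maximal operator. We always assume:

**(A)** $F(M,y)$ is convex in $M$ and $\mathbb Z^d$-periodic in $y$, $F(0,y)=0$, and
$$F(M,y)-F(P,y)\le\mathcal P^+(M-P),\qquad |F(M,y)-F(M,y')|\le C|M||y-y'|^\alpha .$$

Concave operators reduce to this case by $u\mapsto-u$. For (1.1) we also assume one of the following.

- **(H)** $F$ is positively 1-homogeneous in $M$. Then (1.1) is a Bellman equation $F(D^2u^\varepsilon,x/\varepsilon)=0$.
- **(S)** $F$ is $C^\infty$. This is the scaling of Kim and Lee [18], and it includes linear equations with smooth coefficients.

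Put $F_0(M,y)=\lim_{t\downarrow0}F(tM,y)/t$. Thus $F_0=F$ under (H), and $F_0$ is linear under (S). A bar denotes the effective operator.

### 1.1 Previous results

Kim and Lee [18] obtained expansions of every order for oscillating data on a flat initial layer. Their motivation was that "sharp estimates are still open for Dirichlet or Neumann problems of non-divergence type, even for linear equations."

*Nonlinear equations.* Qualitative homogenization is due to Barles and Mironescu [5] in half-spaces and to Feldman [10] in general domains. Feldman and Kim [11] showed that the effective boundary data of a nonlinear operator can be discontinuous at every rational normal. They also pointed out that no known estimate controls a solution by an integral norm of its boundary data. Rates are known for random mixing data [12]. To my knowledge, no rate was known for the periodic nonlinear problem in a curved domain.

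*Linear equations.* A smooth linear equation can be put in divergence form [4], so the theory of Gérard-Varet and Masmoudi [13] applies. The best bounds are due to Armstrong, Kuusi, Mourrat and Prange [2] and to Shen and Zhuge [23]. They give the $L^2$ rates $\varepsilon^{1/4-}$ for $d=2$ and $\varepsilon^{1/2-}$ for $d\ge3$. I know of no better interior bound for general oscillating coefficients. For non-oscillating operators, pointwise bounds follow from stationary phase [1].

*Non-oscillating data.* Camilli and Marchi [8] and Caffarelli and Souganidis [7] proved rates with non-explicit exponents. See [25] for recent results under a Cordes condition. The rate $O(\varepsilon)$ was known for smooth $F$ [17], and it is generically optimal for linear equations [14].

### 1.2 New results

For each unit vector $\nu$, the equation $\bar F_0(D^2\Psi)=0$ has a positive solution $\Psi_\nu$ in $\{x\cdot\nu>0\}$ that vanishes on the boundary away from $0$ and is homogeneous of a negative degree $-\beta_\nu$. The number $\beta_\nu$ is unique [3, Theorem 1]. Set $\beta=\beta(\bar F_0)=\inf_\nu\beta_\nu$. Linear operators have $\beta=d-1$. We check in Section 2 that

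$$0<\beta(\mathcal P^+)\le\beta(\bar F_0)\le d-1,\qquad\beta(\mathcal P^+)\le(d-1)\lambda/\Lambda. \tag{1.2}$$

For $\xi\in\mathbb Z^d\setminus\{0\}$, let $x_\xi\in\partial\Omega$ be the point with inner normal $\xi/|\xi|$. Define

$$\delta(x)=\operatorname{dist}(x,\partial\Omega),\qquad \ell(x)=\inf_{\xi}|\xi|^2|x-x_\xi| .$$

Then $\delta\le\ell\le\operatorname{diam}\Omega$.

**Theorem 1.** *Let*
$$\gamma_*=\min\Big(\frac\beta2,\frac23\Big)\ \text{ under (H)},\qquad \gamma_*=\min\Big(\frac{d-1}2,1\Big)\ \text{ under (S)}.$$
*The solutions of (1.1) converge locally uniformly to a solution $\bar u$ of $\bar F_0(D^2\bar u)=0$. For every $0<\gamma<\gamma_*$ and $\eta>0$ there is $C$ such that*
$$|u^\varepsilon(x)-\bar u(x)|\le C\varepsilon^{-\eta}\Big(\frac{\varepsilon}{\delta(x)\ell(x)}\Big)^{\gamma}\qquad(x\in\Omega,\ 0<\varepsilon\le1). \tag{1.3}$$
*Consequently:*

- *on each compact subset of $\Omega$, $|u^\varepsilon-\bar u|\le C\varepsilon^\gamma$ for every $\gamma<\gamma_*$;*
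- *for $1\le p<\infty$, $\|u^\varepsilon-\bar u\|_{L^p(\Omega)}\le C\varepsilon^\gamma$ for every $\gamma<\min(\gamma_*,1/p)$.*

For linear equations this doubles the known interior exponents in every dimension, and the known $L^2$ exponent in the plane.

**Theorem 2.** *Assume only (A). Let $\Omega$ be any smooth bounded domain and let $g\in C^{2,\alpha}(\partial\Omega)$. Let $u^\varepsilon$ and $\bar u$ solve $F(D^2u^\varepsilon,x/\varepsilon)=0$ and $\bar F(D^2\bar u)=0$ with boundary data $g$. Then $\|u^\varepsilon-\bar u\|_{L^\infty(\Omega)}\le C\varepsilon$.*

**Theorem 3.** *Let $\Omega$ be the unit ball.*

*(a) Let $F=\mathcal P^+$ and suppose $\beta<2$. There are a smooth $g=g(y)$, a ball $B\Subset\Omega$ and a sequence $\varepsilon\to0$ such that $u^\varepsilon-\bar u\ge c\,\varepsilon^{\beta/2}$ on $B$.*

*(b) If $d\ge3$, there are a smooth linear $F$ and a polynomial $g=g(x)$ such that $u^\varepsilon-\bar u\ge c\,\varepsilon$ on $B_{1/2}$ for small $\varepsilon$.*

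*(c) If $F=\mathcal P^+$ and $g=g_0(y_d)$ is nonconstant, then $\|u^\varepsilon-\bar u\|_{L^p}\ge c\,\varepsilon^{1/p}$ for small $\varepsilon$.*

The choice $\lambda=\Lambda$ is allowed, so (a) includes the planar Laplacian. Hence the exponents in Theorem 1 are optimal for the class (S) in every dimension.

For the class (H) with given $\lambda,\Lambda$, the optimal interior exponent is exactly $\beta(\mathcal P^+)/2$ whenever $\beta(\mathcal P^+)\le4/3$. By (1.2), this holds if $\Lambda/\lambda\ge3(d-1)/4$, and so always when $d=2$. Unlike the linear exponent, it tends to zero as $\Lambda/\lambda\to\infty$.

We do not prove the endpoint $\gamma=\gamma_*$, and we do not claim that $2/3$ is optimal under (H) when $\beta>4/3$. Operators that are neither convex nor concave, and Neumann conditions, are not treated.

### 1.3 Method

The proof avoids any global regularity of the effective boundary data. It has three main steps.

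1. Half-space solutions are semiconvex in the *position of the boundary*. This squares the decay given by the almost-period argument of [10].
2. Near every interior point there is a boundary point with a suitably badly approximable normal. We find it by a version of Schmidt's game [22]. The resulting errors are summed by gluing singular solutions at all rational points, at the cost of a logarithm. Singular barriers were used qualitatively in [10].
3. In the interior, we subtract squared second differences before applying Krylov's mollification argument [20]. This Bernstein-type correction absorbs the third derivatives in the homogenization error.

## 2. Tools

Constants $c,C$ never depend on $\varepsilon$, and we may assume that $\varepsilon$ is small. We write $f\approx f'$ if $cf\le f'\le Cf$. Assumption (A), with its constants, is preserved by $F\mapsto t^{-1}F(tM,y+y_0)$.

### 2.1 Results we quote

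**(F1)** For small $\alpha$, Dirichlet problems for operators satisfying (A) with $C^{2,\alpha}$ data have $C^{2,\alpha}$ solutions, with the usual local and global estimates [6, 21, 24]. The difference of two solutions solves a linear uniformly elliptic equation. For such equations we use the Krylov–Safonov estimates, Hopf's lemma, the maximum principle for bounded solutions in half-spaces, and the Lipschitz estimate at the boundary for $C^{1,\alpha}$ data [6, 24].

**(F2)** The cell problem $F(M+D^2\chi,y)=\bar F(M)$, $\chi(0,M)=0$, has a unique periodic solution, and $\|\chi(\cdot,M)\|_{C^{2,\alpha}}\le C|M|$. The operator $\bar F$ satisfies (A) and inherits homogeneity or linearity from $F$ [9, 19]. The Harnack inequality on the torus gives $|\chi(y,M)-\chi(y,P)|\le C|M-P|$.

**(F3)** If $F(D^2u,x/\varepsilon)=0$ in $B_{2r}$, then $r|Du|+r^2|D^2u|\le C\sup_{B_{2r}}|u|$ in $B_{3r/2}$. This is the interior estimate of [19, Section 6]. If $A$ is smooth, periodic and elliptic, then by [4]
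$$[Dw]_{C^{1/2}(B_r)}\le Cr^{-3/2}\sup_{B_{2r}}\big(|w|+r^2|A(y):D^2w|\big).$$

**(F4)** (Flatness theorem [16].) Let $K$ be a symmetric convex body with $\max_{z\in K}\xi\cdot z\ge1$ for all $\xi\in\mathbb Z^d\setminus\{0\}$. Then $C_dK+\mathbb Z^d=\mathbb R^d$.

### 2.2 Singular solutions

Let $\mathcal M$ be $\mathcal P^+$ or $\bar F_0$. It is convex and positively homogeneous, hence subadditive, and $\mathcal M\le\mathcal P^+$. If $f$ is increasing and concave, then

$$\mathcal M(D^2f(G))\le f'(G)\,\mathcal M(D^2G)+\lambda f''(G)|DG|^2. \tag{2.1}$$

By (F1), $\Psi_\nu$ is $C^2$ on the closed half-space minus $0$. Euler's identity and Hopf's lemma give
$$\Psi_\nu\approx(x\cdot\nu)|x|^{-\beta_\nu-1},\qquad|D\Psi_\nu|\approx|x|^{-\beta_\nu-1}.$$

Suppose a positive $C^2$ subsolution vanishes on the flat boundary and is homogeneous of degree $-b<0$. The maximum principle bounds it by $C\Psi_\nu$ outside $B_1$, so $\beta_\nu\le b$. The inequalities (1.2) follow by applying this to three functions:

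- $\Psi_\nu$, which is a subsolution of $\mathcal P^+$;
- the Poisson kernel of a linear minorant of $\bar F_0$;
- $x_d|x|^{-1-(d-1)\lambda/\Lambda}$, which solves the equation with coefficients $\lambda I+(\Lambda-\lambda)x\otimes x/|x|^2$.

**Lemma 2.1.** *Let $0<b<\beta$. On $\{x\cdot\nu\ge0\}\setminus\{0\}$ there is a $C^2$ function $\Psi_{\nu,b}$ such that, uniformly in $\nu$,*
$$\bar F_0(D^2\Psi_{\nu,b})\le0,\qquad\Psi_{\nu,b}\approx|x|^{-b},\qquad|D^j\Psi_{\nu,b}|\le C|x|^{-b-j}\quad(j\le2).$$

*Proof.* Extend $\Psi_\nu$ to a homogeneous $C^2$ function on $\mathbb R^d\setminus\{0\}$. By (2.1), for small $c$ the function $(\Psi_\nu+c|x|^{-\beta_\nu})^{b/\beta_\nu}$ is positive and a strict supersolution on the closed half-sphere. It therefore works for all nearby normals. Finitely many such functions cover all $\nu$. ∎

### 2.3 Comparison with approximate solutions

In this subsection $\Omega$ is any smooth bounded domain. Let $\varrho$ solve $\mathcal P^+(D^2\varrho)=-1$ with zero boundary data. Then $\varrho\approx\delta$, and $|D\varrho|\ge c$ near $\partial\Omega$. Given $a\in(0,1)$ and $L>0$, put
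$$k(t)=\min(t^a,t^{-a}),\qquad \zeta_L=\frac{\varrho^a}{L^a+\varrho^a}.$$
By (2.1), with constants independent of $L$,

$$0\le\zeta_L\le1,\qquad|D\zeta_L|\le C\frac{k(\delta/L)}{\delta},\qquad\mathcal P^+(D^2\zeta_L)\le-c\,\frac{k(\delta/L)}{\delta^2}. \tag{2.2}$$

Let $\phi>0$ satisfy $\mathcal M(D^2\phi)\le0$, and let $0<\theta<1$. The geometric mean is concave and increasing, so $\Phi=\phi^\theta(1+\zeta_L)^{1-\theta}$ satisfies

$$\phi^\theta\le\Phi\le2\phi^\theta,\qquad\mathcal M(D^2\Phi)\le-c\,\phi^\theta\,k(\delta/L)\,\delta^{-2}. \tag{2.3}$$

Let $H$ be an operator with $H(M,x)-H(P,x)\le\mathcal M(M-P)$. Write $B_x=\overline B(x,\delta(x)/4)$. The *defect* of a bounded function $W$ is
$$E_W(x)=\inf\Big\{\sup_{B_x}|W-w|\ :\ w\in C(B_x)\text{ is a classical solution of }H(D^2w,\cdot)=0\Big\}.$$

**Lemma 2.2.** *Let $u$ be a bounded classical solution of $H=0$ in $\Omega$. Let $\mathcal O\subset\Omega$ and $\mathcal O^*=\bigcup_{x\in\mathcal O}B_x$. Suppose that $0\le\Phi\in C^2(\Omega)$ satisfies*
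$$\mathcal M(D^2\Phi)\le-64d\Lambda\,E_W(x)/\delta(x)^2\quad\text{on }B_x,\text{ for every }x\in\mathcal O.$$
*Suppose also that $W-u\le\Phi$ on $\mathcal O^*\setminus\mathcal O$, and that $\limsup(W-u-\Phi)\le0$ as $x\to\partial\Omega$ within $\mathcal O$. Then $W-u\le\Phi$ in $\mathcal O$. The same statement holds for $u-W$.*

This is a consistency argument of the type used for monotone schemes. A similar local comparison appears in [15].

*Proof.* Replace $\Phi$ by $\Phi+\sigma\varrho$ with $\sigma>0$, and suppose that $m=\sup_{\mathcal O}(W-u-\Phi)>0$. Maximizing sequences stay in some set $\{\delta\ge\delta_0\}$. Given $\iota>0$, choose such a point $x$ where the value exceeds $m-\iota$. Choose a solution $w$ with $|W-w|\le E+\iota$ on $B_x$, where $E=E_W(x)$.

The function $z=w-u-\Phi$ satisfies $z(x)\ge m-E-2\iota$, and $z\le m+E+\iota$ on $B_x$. By subadditivity, $\mathcal M(D^2z)\ge64d\Lambda E/\delta(x)^2+\sigma$. Comparison with a paraboloid gives
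$$z(x)\le\max_{\partial B_x}z-2E-\frac{\sigma\delta_0^2}{32d\Lambda}.$$
This is impossible for small $\iota$. Finally let $\sigma\to0$. The proof for $u-W$ is the same. ∎

## 3. Interior homogenization

**Proposition 3.1.** *Assume (A), and let $U$ be smooth and bounded. Let $u,v$ have $C^2(\overline U)$ norms at most $N$, with $|F(D^2u,x/\varepsilon)|\le N\varepsilon$ and $\bar F(D^2v)=0$. Then*
$$\sup_U|u-v|\le\sup_{\partial U}|u-v|+CN\varepsilon .$$
*The constant is uniform over uniformly smooth families of domains.*

*Proof.* By scaling, take $N=1$. Extend $u$ and $v$ to $\mathbb R^d$ with bounded $C^2$ norms. Fix $h\in\varepsilon\mathbb N$ with $\sqrt\varepsilon\le h\le2\sqrt\varepsilon$. Here $\delta,\varrho,\zeta_L$ refer to $U$. For any fixed $C_1$, the function $\Theta=\varepsilon(\varrho+\zeta_h)$ satisfies

$$0\le\Theta\le C\varepsilon,\qquad\mathcal P^+(D^2\Theta)\le-\varepsilon-c\,\mathbf 1_{\{\delta\le2C_1h\}}. \tag{3.1}$$

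We take $C_1$ so large that, when $\delta(x)>C_1h$, every translate and average used below stays in $U$.

**Step 1: a strict supersolution.** Let $\mathcal E=\{e_i\}\cup\{e_i+e_j\}_{i<j}$. For $f\in\{u,v\}$ and $e\in\mathcal E$, put $\Delta_ef=f(\cdot+he)+f(\cdot-he)-2f$. Choose $C_0$ with $|\Delta_ef|\le C_0h^2$, and set
$$p_e=C_0h^2-\Delta_ef\ge0,\qquad f^\sharp=f-\frac{c_0}{h^2}\sum_ep_e^2,\qquad q=\frac1{h^2}\sum_e|\Delta_eDf|^2 .$$
Then
$$D^2f^\sharp=\Big(D^2f+\frac{2c_0}{h^2}\sum_ep_e\,\Delta_eD^2f\Big)-\frac{2c_0}{h^2}\sum_e\Delta_eDf\otimes\Delta_eDf .$$
For small $c_0$, the bracket is a convex combination of $D^2f(x)$ and the matrices $D^2f(x\pm he)$. Since $he\in\varepsilon\mathbb Z^d$, convexity and ellipticity give

$$F(D^2u^\sharp,x/\varepsilon)\le\varepsilon-cq_u,\qquad\bar F(D^2v^\sharp)\le-cq_v\qquad\text{where }\delta>2h. \tag{3.2}$$

Also $|f^\sharp-f|\le Ch^2$ and $|D^2f^\sharp|\le C$. The function $\sqrt q$ is bounded and has Lipschitz constant at most $C/h$.

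**Step 2: mollification.** Let $\tau_e$ be the image of the measure $(1-|s|)_+ds$ under $s\mapsto se$. Let $J$ be the convolution of the standard mollifier $J_0$ with all the $\tau_e$, and let $J^e$ be the same convolution with $\tau_e$ omitted. A subscript $h$ denotes the mass-preserving rescaling.

Put $W=J_h*f^\sharp$. Then $|W-f|\le C\varepsilon$ and $|D^{2+j}W|\le Ch^{-j}$.

We have $\partial_{ee}J_h*Df=h^{-2}J^e_h*\Delta_eDf$, and the $\partial_{ee}$ span all second derivatives. Moreover $|D(f^\sharp-f)|\le Ch\sqrt q$. Hence
$$h|D^3W|\le C\,\mathcal K_h*\sqrt q,\qquad\mathcal K=|D^2J|+\sum_eJ^e .$$
The kernel $\mathcal K$ is Lipschitz and satisfies $\mathcal K^2\le CJ$. Indeed, $|D^2J_0|^2\le CJ_0$, and Jensen's inequality preserves this under convolution. Also $J=\tau_e*J^e\ge c(J^e)^2$, because $J^e$ is nonnegative, bounded and Lipschitz.

For a function $\varphi$ and $y\in\mathbb T^d$, define
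$$[\varphi](x,y)=\varepsilon^d\sum_{z\in\varepsilon(y+\mathbb Z^d)}J_h(x-z)\varphi(z).$$
Then $\int[\varphi]\,dy=J_h*\varphi$. The Fourier transform of $J$ vanishes to second order on $\mathbb Z^d\setminus\{0\}$. By Poisson summation, $[\varphi](x,y)=\varphi(x)$ for affine $\varphi$. In particular, the weights sum to one.

Replacing $\mathcal K_h*\sqrt q$ by its Riemann sum over $\varepsilon(y+\mathbb Z^d)$ costs at most $C\varepsilon/h$. Cauchy–Schwarz and $\mathcal K^2\le CJ$ then give

$$h^2|D^3W(x)|^2\le C[q](x,y)+C\varepsilon\qquad\text{for every }y. \tag{3.3}$$

**Step 3: the upper bound for $u-v$.** Take $f=v$. Where $\delta>C_1h$, Jensen's inequality, (3.2), and (3.3) integrated in $y$ give
$$\bar F(D^2W)\le C\varepsilon-ch^2|D^3W|^2.$$
The oscillation $o(x)$ of $D^2W$ on $B(x,\varepsilon)$ is at most $C\varepsilon|D^3W(x)|+C\varepsilon^2/h^2$. Since $h^2\approx\varepsilon$, for any fixed $C_2$ we get

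$$\bar F(D^2W)+C_2\,o\le C\varepsilon+C\,\mathbf 1_{\{\delta\le C_1h\}}. \tag{3.4}$$

Let $x_0$ maximize $u-W-\varepsilon^2\chi(x/\varepsilon,D^2W(x))-C_3\Theta$ over $\overline U$. Suppose that $\delta(x_0)>\varepsilon$. Put $M=D^2W(x_0)$ and
$$w=W+\varepsilon^2\chi(x/\varepsilon,M)+C_3\Theta+C\,o(x_0)|x-x_0|^2 .$$
Since $\chi$ is Lipschitz in $M$, the value of $u-w$ at $x_0$ is at least its maximum on $\partial B(x_0,\varepsilon)$. So $u-w$ has an interior maximum in this ball. At that point,
$$-\varepsilon\le F(D^2w,x/\varepsilon)\le\bar F(M)+C_2\,o(x_0)+C_3\mathcal P^+(D^2\Theta),$$
with $C_2$ independent of $C_3$. For large $C_3$ this contradicts (3.1) and (3.4). Hence $\delta(x_0)\le\varepsilon$, and $u-v\le\sup_{\partial U}|u-v|+C\varepsilon$.

**Step 4: a linear inequality.** Let $L=A(y):D^2$, where $A$ is periodic and Hölder continuous and $\lambda I\le A\le\Lambda I$. Let $m$ be its invariant probability measure. We claim that

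$$\|D\varphi\|_{L^2(m)}\le C(d,\lambda,\Lambda)\|L\varphi\|_{L^2(m)}\qquad(\varphi\in C^2(\mathbb T^d)). \tag{3.5}$$

By the parabolic Harnack inequality, the operator $e^{tL}-\int\cdot\,dm$ has norm at most $Ce^{-ct}$ on $L^\infty$, as in [18, Lemma 3.1]. Its norm on $L^1(m)$ is at most $2$. By interpolation it decays exponentially on $L^2(m)$. Integrating in $t$ gives $\|\varphi-\int\varphi\,dm\|_{L^2(m)}\le C\|L\varphi\|_{L^2(m)}$. Finally, $\int L(\varphi^2)\,dm=0$ gives
$$\int AD\varphi\cdot D\varphi\,dm=-\int\Big(\varphi-\int\varphi\,dm\Big)L\varphi\,dm,$$
and (3.5) follows.

**Step 5: the upper bound for $v-u$.** Take $f=u$. It suffices to prove that $\bar F(D^2W)\le C\varepsilon$ where $\delta>C_1h$. Indeed, $W+C\Theta$ is then a supersolution of $\bar F$ in $U$, and we compare it with $v$.

Set $G=[D^2u^\sharp]$ and $w=\varepsilon^{-2}([u^\sharp]-W)$. The identity $(D_x+\varepsilon^{-1}D_y)[\varphi]=[D\varphi]$ gives

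$$G=D^2W+D_y^2w+2\varepsilon\operatorname{sym}D_xD_yw+\varepsilon^2D_x^2w, \tag{3.6}$$

and also
$$D_y^2w=[D^2u^\sharp]-2\operatorname{sym}D_x[Du^\sharp]+D_x^2[u^\sharp].$$
Subtracting an affine function from $u^\sharp$ does not change $w$. Subtracting its tangent plane at $x$, we see that $|D_x^jD_y^2w|\le Ch^{-j}$. Since $w$ is periodic with mean zero in $y$, the same bound holds for $D_x^jD_yw$ and $D_x^jw$.

Fix $x_0$ with $\delta(x_0)>C_1h$, and put $M=D^2W(x_0)$ and $\chi=\chi(\cdot,M)$. By convexity, (3.2) and (3.3),
$$F(G(x,y),y)\le C_4\varepsilon-ch^2|D^3W(x)|^2\qquad(|x-x_0|\le h).$$
Mollify $F$ in the matrix variable at scale $c\varepsilon$, and let $A(y)$ be its gradient at $M+D^2\chi(y)$. Then $A$ is as in Step 4, and for every $P$,
$$F(P,y)\ge\bar F(M)+A(y):(P-M-D^2\chi(y))-\varepsilon.$$
Therefore, for $|x-x_0|\le h$,
$$s(x,y):=(C_4+1)\varepsilon-\bar F(M)-A(y):\big(G(x,y)-M-D^2\chi(y)\big)\ \ge\ ch^2|D^3W(x)|^2 .$$

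We have $0\le s\le C$ and $|D_x^2s|\le Ch^{-2}$, so Taylor's formula gives $|D_xs|\le Ch^{-1}\sqrt s$ at $x_0$. Differentiating the definition of $s$ and using (3.6), we obtain at $x_0$
$$|L\,\partial_{x_i}w|\le|\partial_{x_i}s|+C|D^3W|+C\le C(h^{-1}\sqrt s+1).$$
Put $S=\int s(x_0,y)\,dm$. By (3.5), $\|D_xD_yw(x_0,\cdot)\|_{L^2(m)}\le C(h^{-1}\sqrt S+1)$.

Now integrate the definition of $s(x_0,\cdot)$ against $m$. The terms $Lw$ and $L\chi$ have integral zero, so
$$\bar F(M)\le-S+C\varepsilon\|D_xD_yw\|_{L^2(m)}+C\varepsilon\le-S+C\sqrt{\varepsilon S}+C\varepsilon\le C\varepsilon. \qquad∎$$

**Corollary 3.2.** *Let $0<\theta<1$ and $F(D^2u,x/\varepsilon)=0$ in $B_{2r}$. There is a solution of $\bar F(D^2w)=0$ in $B_r$ with*
$$\sup_{B_r}|u-w|\le C(\varepsilon/r)^\theta\inf_{l\text{ affine}}\ \sup_{B_{2r}}|u-l| .$$
*Under (H) or (S), the same holds for the solution of (1.1), with $\bar F_0$ in place of $\bar F$.*

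*Proof.* Subtract the best affine function, rescale to $r=1$, and put $n=\sup_{B_2}|u|$. We may assume $\varepsilon\le1/4$. By (F3), $\|u\|_{C^2(B_{3/2})}\le Cn$. For (1.1) under (S) we have $n\le C$, so Taylor's formula gives $|F_0(D^2u,x/\varepsilon)|\le Cn\varepsilon^2$.

Let $w$ solve the effective equation in $B_1$, with boundary data the mollification of $u$ at scale $\varepsilon$. For any small $\alpha'\le1-\theta$, (F1) gives $\|w\|_{C^2}\le Cn\varepsilon^{-\alpha'}$. Apply Proposition 3.1. ∎

**Proof of Theorem 2.** We have $\bar u\in C^2(\overline\Omega)$. Comparison with $\bar u\pm C\varrho$ gives $|u^\varepsilon-\bar u|\le C\delta$. Let
$$X=\sup_\Omega\frac{|u^\varepsilon-\bar u|}{\varepsilon+\varepsilon^{3/4}\delta^{1/2}} .$$
Take $a=1/2$ and $\mathcal O=\{\delta>K\varepsilon\}$, with $K$ large. By Corollary 3.2, the defect of $u^\varepsilon$ for $H=\bar F$ satisfies, in $\mathcal O$,
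$$E_{u^\varepsilon}\le C\Big(\frac\varepsilon\delta\Big)^{3/4}\big(\delta^2+X\varepsilon+X\varepsilon^{3/4}\delta^{1/2}\big)\le C(1+XK^{-3/4})\Big(\varepsilon^{3/4}k(\delta)+\varepsilon\,k\Big(\frac{\delta}{K\varepsilon}\Big)\Big).$$
Apply Lemma 2.2 with $\mathcal M=\mathcal P^+$ and
$$\Phi=CK\varepsilon+C(1+XK^{-3/4})(\varepsilon^{3/4}\zeta_1+\varepsilon\zeta_{K\varepsilon}).$$
This gives $X\le CK+CXK^{-3/4}$, so $X\le C$ for a fixed large $K$.

Thus $|u^\varepsilon-\bar u|\le C\varepsilon$ where $\delta\le\sqrt\varepsilon$, and $|u^\varepsilon-\bar u|\le C\delta^2$ where $\delta\ge\sqrt\varepsilon/2$. Applying (F3) to $u^\varepsilon$ minus tangent planes of $\bar u$, we find that $u^\varepsilon$ is bounded in $C^2$ on $U=\{\delta>\sqrt\varepsilon\}$. Proposition 3.1 on $U$ completes the proof. ∎

## 4. The half-space problem

Fix a unit vector $\nu$ and $\psi=g(p,\cdot)$ with $p\in\partial\Omega$. Constants in this section do not depend on $\nu$ or $p$. Let $v_s$ be the bounded solution of
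$$F(D^2v_s,y)=0\ \text{ in }\{y\cdot\nu>s\},\qquad v_s=\psi\ \text{ on }\{y\cdot\nu=s\}.$$
By (F1), $v_s$ is bounded in $C^{2,\alpha}$. For $t\ge0$ define
$$V(y,t)=v_{y\cdot\nu-t}(y).$$
This is the value at $y$ when the boundary is at distance $t$. By uniqueness, $V$ is $\mathbb Z^d$-periodic in $y$. Also $V(\cdot,0)=\psi$.

**Lemma 4.1.** *Uniformly in $y$, the function $V(y,\cdot)$ is Lipschitz and semiconvex. Under (S), each of its derivatives is bounded.*

*Proof.* For $s<s'$ we have $|v_s-v_{s'}|\le C(s'-s)$ on $\{y\cdot\nu=s'\}$. The maximum principle extends this to $\{y\cdot\nu>s'\}$, which gives the Lipschitz bound.

*Semiconvexity.* We treat $s=0$; other values are the same. Let $0<h\le1$ and write $y=(y',y\cdot\nu)$. Put $e=v_{-h}-\psi$ and $w=v_{-h}-v_0$. Then $|w|\le Ch$. The boundary values
$$w(y',0)=e(y',0)=\int_{-h}^0\partial_\nu e(y',t)\,dt$$
have $C^{1,\alpha}$ norm at most $Ch$. The boundary Lipschitz estimate gives $w(y',h)=e(y',0)+O(h^2)$. Since $e(y',-h)=0$, at the point $(y',h)$ we have
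$$v_h+v_{-h}-2v_0=2w-e=-\big(e(y',h)-2e(y',0)+e(y',-h)\big)+O(h^2)=O(h^2).$$
By convexity, $\frac12(v_h+v_{-h})$ is a supersolution in $\{y\cdot\nu>h\}$. Hence $v_h+v_{-h}-2v_0\ge-Ch^2$ there.

*Case (S).* Let $v^R_s$ solve the equation in the slab $\{s<y\cdot\nu<R\}$, $R\ge s+1$, with data $\psi$ on both faces. It depends smoothly on $s$. To see this, map the slab affinely to a fixed one and apply the implicit function theorem in spaces of bounded Hölder functions. The linearization is invertible by the maximum principle and the Schauder estimates.

Put $w_j=\partial_s^jv_s^R$, and let $t$ be the distance to the boundary of the slab. We claim that, uniformly in $R$ and $s$, each $w_j$ is bounded in every $C^i$, and
$$|D^iw_j|\le C_{ij}(1+t)^{-3/2}\qquad(i\ge2).$$
For $j=0$ this holds with $(1+t)^{-2}$, by (F3) and the Schauder estimates on unit balls.

For $j\ge1$ we have $\tilde A:D^2w_j=f_j$, where $\tilde A=D_MF(D^2w_0,y)$. Each term of $f_j$ contains at least two factors $D^2w_i$ with $1\le i<j$. By induction, $f_j$ and its derivatives are $O((1+t)^{-3})$. Differentiating the boundary condition shows that the boundary values of $w_j$ are bounded in every $C^i$.

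Let $t_1,t_2$ be the distances to the two faces. The barrier $C(3-(1+t_1)^{-1}-(1+t_2)^{-1})$ bounds $w_j$, and the Schauder estimates bound its derivatives. It follows that $|D_MF(0,y):D^2w_j|\le C(1+t)^{-2}$. By the linear estimate in (F3), $w_j$ is within $C(1+t)^{-3/2}$ of an affine function on each unit ball. The Schauder estimates now give the claim.

Finally, $|v_s^R-v_s|\le C(y\cdot\nu-s)/(R-s)$. Letting $R\to\infty$ gives $|\partial_s^jv_s|\le C_j$. ∎

Let $\kappa=2$ under (H). Under (S), let $\kappa\ge2$ be any integer. Put
$$\omega(t)=\operatorname*{osc}_{\mathbb T^d}V(\cdot,t)=\operatorname*{osc}_{\mathbb T^d\times[t,\infty)}V.$$
The second equality follows from the maximum principle. Lemma 4.1 and one-dimensional interpolation give

$$|\partial_tV|\le C\omega(t)^{1-1/\kappa}\quad\text{a.e. on }[t+1,\infty),\text{ for every }y. \tag{4.1}$$

For $\kappa=2$, this is the bound $|f'|\le h^{-1}\operatorname{osc}f+Ch$ for a semiconvex function $f$.

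**Proposition 4.2.** *Let $\Pi$ be the orthogonal projection onto $\nu^\perp$. Suppose that $N\ge1$ and $|\xi|\,|\Pi\xi|\ge1/N$ for all $\xi\in\mathbb Z^d\setminus\{0\}$. Then there is a constant $V_\infty$ such that*
$$|V-V_\infty|\le C(1+t/N)^{-\kappa},\qquad|\partial_tV|\le C(1+t/N)^{1-\kappa}.$$

*Proof.* For $R\ge N$, let $K=\{|\Pi z|\le R,\ |z\cdot\nu|\le N/R\}$. Then
$$\max_{z\in K}\xi\cdot z=R|\Pi\xi|+\frac NR|\xi\cdot\nu|\ge\max\Big(R|\Pi\xi|,\frac NR|\xi|\Big)\ge1,$$
so (F4) applies.

Fix a small $\sigma>0$, let $t\ge N/\sigma$, and take $R=\sigma t$. Given $y$ and $y'$, we can translate $y'$ by an integer vector so that
$$|y'-y|\le2C_d\,\sigma t\le t/4,\qquad|(y'-y)\cdot\nu|\le C_dN/(\sigma t).$$
With $s=y\cdot\nu-t$ we have $v_s(y)=V(y,t)$ and $v_s(y')=V(y',t+(y'-y)\cdot\nu)$. The Hölder estimate in $B(y,t/2)$ gives $|v_s(y)-v_s(y')|\le C\sigma^\alpha\omega(t/2)$. Together with (4.1), this yields
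$$\omega(t)\le C\sigma^\alpha\omega(t/2)+\frac{CN}{\sigma t}\,\omega(t/2)^{1-1/\kappa}.$$
For small $\sigma$, Young's inequality gives $\omega(t)\le2^{-\kappa-1}\omega(t/2)+C(N/t)^\kappa$. Iterating, $\omega(t)\le C(1+t/N)^{-\kappa}$. The derivative bound follows from (4.1) and Lemma 4.1. ∎

## 5. Proof of Theorem 1

Let $\nu(p)$ be the inner normal at $p\in\partial\Omega$. The map $p\mapsto\nu(p)$ is bi-Lipschitz, and $|\xi\wedge\xi'|\ge1$ for nonparallel integer vectors. Hence

$$|x_\xi-x_{\xi'}|\ge\frac{c_*}{|\xi||\xi'|}\qquad\text{whenever }x_\xi\ne x_{\xi'}. \tag{5.1}$$

Let $\Gamma=\{p\in\partial\Omega:\ell(p)>0\}$. For $p\in\Gamma$ and $\nu=\nu(p)$,
$$|\xi||\Pi\xi|\ge c|\xi|^2\min_\pm|p-x_{\pm\xi}|\ge c\,\ell(p).$$
So Proposition 4.2 applies with $N=C/\ell(p)$. We define the effective boundary value by $\bar g(p)=V_\infty$.

### 5.1 The estimate near a point of $\Gamma$

**Lemma 5.1.** *For $0<\mu<1$, $p\in\Gamma$ and $x\in\Omega$,*
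$$|u^\varepsilon(x)-\bar g(p)|\le C\Big(\frac{|x-p|}{\ell(p)}\Big)^\mu+C\min\Big(1,\frac{\varepsilon}{\delta(x)\ell(p)}\Big)^\kappa .$$

*Proof.* Put $W(x)=V(x/\varepsilon,\delta(x)/\varepsilon)$ and $H(M,x)=\varepsilon^{-2}F(\varepsilon^2M,x/\varepsilon)$. On $\partial\Omega$ we have $|u^\varepsilon-W|\le C|x-p|$. For fixed $x\in\Omega$, the function
$$w(z)=V\Big(\frac z\varepsilon,\frac{\delta(x)+\nu\cdot(z-x)}\varepsilon\Big)$$
has the form $v_s(z/\varepsilon)$. It therefore solves $H=0$ in $B_x$.

Almost everywhere, $D\delta(z)$ is the normal at the boundary point nearest to $z$, so $|D\delta(z)-\nu|\le C|z-p|$. With $r=|x-p|$, the second arguments of $V$ in $W$ and in $w$ differ by at most $Cr\delta(x)/\varepsilon$ on $B_x$.

Put $T=\delta(x)/(\varepsilon N)$ and $a=\min(\mu,1-\mu)$. Since $\kappa\ge2$, Proposition 4.2 gives
$$E_W(x)\le C\min\big(rN\min(T,1),\ (1+T)^{-2}\big)\le C(rN)^\mu k(T).$$

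Choose $\mu'\in(\mu,1)$. By (2.1), for small $c$ the function $\phi=(\nu\cdot(x-p)+c|x-p|)^{\mu'}$ is a supersolution of $\mathcal P^+$. By convexity of $\Omega$, $\phi\approx|x-p|^{\mu'}$.

Apply Lemma 2.2 with $\mathcal O=\Omega$, using $CN^\mu$ times the barrier (2.3) with $\theta=\mu/\mu'$ and $L=\varepsilon N$. This gives $|u^\varepsilon-W|\le C(N|x-p|)^\mu$. Proposition 4.2 bounds $|W-\bar g(p)|$ by the second term. ∎

### 5.2 Choosing the boundary point

**Lemma 5.2.** *For every $x\in\Omega$ there is $p\in\Gamma$ with $|p-x|\le2\delta(x)$ and $\ell(p)\ge c\,\ell(x)$.*

*Proof.* Let $p_0$ be a boundary point nearest to $x$, and let $r_j=8^{-j}\delta(x)$. Suppose $p_j$ is chosen. By (5.1), the ball $\overline B(p_j,r_j)$ contains at most one point $x_\xi$ with $|\xi|^2<c_*/(2r_j)$. If such a point lies within $r_j/4$ of $p_j$, let $p_{j+1}$ be any boundary point at distance $r_j/2$ from $p_j$. Otherwise let $p_{j+1}=p_j$.

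The limit $p$ satisfies $|p-p_j|\le4r_j/7$ for all $j$. Hence
$$|p-x_\xi|\ge r_j/8\qquad\text{whenever }|\xi|^2<c_*/(2r_j).$$
Given $\xi$, take the least such $j$. If $j\ge1$, then $|\xi|^2\ge c_*/(16r_j)$, so $|\xi|^2|p-x_\xi|\ge c_*/128\ge c\,\ell(x)$. If $j=0$, then $|x-x_\xi|\le17|p-x_\xi|$, so $|\xi|^2|p-x_\xi|\ge\ell(x)/17$. ∎

### 5.3 A supersolution with poles at the rational points

**Lemma 5.3.** *Let $0<b<\beta$ and $c_1>0$. There is $\phi>0$ with $\bar F_0(D^2\phi)\le0$ in $\Omega$ such that*
$$\phi\le C|\log\varepsilon|\,\ell^{-b}\ \text{ in }\Omega,\qquad\phi\ge c\,\ell^{-b}\ \text{ where }\delta\ge c_1\varepsilon.$$

*Proof.* For dyadic $Q\ge1$, let $\mathcal R_Q=\{x_\xi:|\xi|\le Q\}$ and $r=c_*/(2Q^2)$. By (5.1), the balls $B(p,r)$ with $p\in\mathcal R_Q$ are disjoint. Let $\vartheta\ge0$ be a smooth cutoff, equal to $1$ on $B_{1/2}$ and supported in $B_1$. Put
$$\phi_Q=1+C\zeta_r+\sum_{p\in\mathcal R_Q}\vartheta\Big(\frac{x-p}r\Big)\,r^b\,\Psi_{\nu(p),b}(x-p).$$
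The sum is a supersolution outside the annuli $r/2\le|x-p|\le r$. On these annuli its Hessian is $O(r^{-2})$ and $\delta\le r$, so (2.2) gives $\mathcal P^+(D^2\zeta_r)\le-cr^{-2}$. Thus $\phi_Q$ is a supersolution for a large $C$ independent of $Q$. Moreover,
$$\phi_Q\approx1+\big(Q^2\operatorname{dist}(x,\mathcal R_Q)\big)^{-b}\le C\ell^{-b}.$$

If $\delta(x)\ge c_1\varepsilon$, the infimum defining $\ell(x)$ is attained at some $\xi$ with $|\xi|\le C\varepsilon^{-1/2}$. For $Q\in[|\xi|,2|\xi|)$ we then have $\phi_Q(x)\ge c\,\ell(x)^{-b}$. Take $\phi=\sum_{Q\le2C\varepsilon^{-1/2}}\phi_Q$. ∎

### 5.4 The global estimate

The functions $u^\varepsilon$ are bounded and locally equicontinuous. By Corollary 3.2 and Lemma 5.1, every subsequential limit $\bar u$ solves $\bar F_0(D^2\bar u)=0$ and satisfies

$$|\bar u(x)-\bar g(p)|\le C_\mu\big(|x-p|/\ell(p)\big)^\mu\qquad(x\in\Omega,\ p\in\Gamma,\ 0<\mu<1). \tag{5.2}$$

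We prove (1.3) for *any* bounded solution satisfying (5.2). This also shows that such a solution is unique and that the whole family converges.

Fix $0<\gamma<\gamma_*$. Under (S), choose $\kappa$ so large that $\gamma<\gamma_0:=\kappa/(\kappa+1)$. Under (H) this holds with $\kappa=2$. Put $\mu=\gamma/\gamma_0\in(\gamma,1)$ and
$$X=\delta/\ell\le1,\qquad Y=\varepsilon/\ell^2.$$
Thus $Y/X=\varepsilon/(\delta\ell)$. Both $X$ and $Y$ vary by bounded factors on each $B_x$. Lemmas 5.1 and 5.2, together with (5.2), give

$$|u^\varepsilon(x)-\bar u(x)|+\operatorname*{osc}_{B(x,\delta(x)/2)}u^\varepsilon\le CX^\mu+C\min(1,Y/X)^\kappa. \tag{5.3}$$

Let $\mathcal O=\{X>Y^{\gamma_0}\}$. Outside $\mathcal O$ we have $X^\mu\le Y^\gamma\le(Y/X)^\gamma$, so (5.3) already gives (1.3).

In $\mathcal O$ we have $Y<X\le1$, and hence $\delta\ge c\varepsilon$. On $\mathcal O^*$ we have $(Y/X)^\kappa\le CX$, so the right side of (5.3) is at most $CX^\mu$. This has two consequences. First,
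$$|u^\varepsilon-\bar u|\le CY^\gamma\quad\text{on }\mathcal O^*\setminus\mathcal O .$$
Second, by Corollary 3.2, the defect of $u^\varepsilon$ for $H=\bar F_0$ satisfies
$$E_{u^\varepsilon}\le C(\varepsilon/\delta)^\gamma X^\mu\le C(\varepsilon/\ell)^\gamma\le CY^\gamma\quad\text{in }\mathcal O .$$

Choose $b\in(2\gamma,\beta)$, put $\theta=2\gamma/b$, and take $\phi$ from Lemma 5.3. On $\mathcal O^*$ we have $Y^\gamma\le C\varepsilon^\gamma\phi^\theta$ and $k(\delta)\ge c\varepsilon^a$. Apply Lemma 2.2 with $H=\mathcal M=\bar F_0$, $u=\bar u$ and $W=u^\varepsilon$, using $C\varepsilon^{\gamma-a}$ times the barrier (2.3) with $L=1$. We obtain
$$|u^\varepsilon-\bar u|\le C\varepsilon^{\gamma-a}\phi^\theta\le C\varepsilon^{-a}|\log\varepsilon|\,Y^\gamma\quad\text{in }\mathcal O .$$
Since $a>0$ is arbitrary, this proves (1.3). The bound on compact sets follows from $\ell\ge\delta$.

For the $L^p$ bound, it suffices to show that $(\delta\ell)^{-s}$ is integrable for $0<s<1$. We have
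$$\ell(x)^{-s}\le C+C\sum_{Q\text{ dyadic}}\ \sum_{z\in\mathcal R_Q}(Q^2|x-z|)^{-s}\,\mathbf 1_{\{|x-z|<Q^{-2}\}} .$$
After multiplication by $\delta^{-s}$, each term has integral at most $CQ^{2s-2d}$. Since $\#\mathcal R_Q\le CQ^d$ and $2s<d$, the sum converges. ∎

## 6. Proof of Theorem 3

### Part (b)

Let $\varphi(t)=c\sin2\pi t$ with $c$ small, and consider
$$L=\Delta+2\varphi'(x_1/\varepsilon)\,\partial_{12}-\varphi''(x_1/\varepsilon)\,\partial_{33}.$$
Its invariant measure is Lebesgue measure, so its effective operator is $\Delta$. Take $g=\bar u=x_2x_3^2-x_2^3/3$.

Put $c_0=4\int_0^1(\varphi')^2>0$, and let $\psi$ be periodic with $\psi''=c_0-4(\varphi')^2$. A direct computation gives
$$L\big(\bar u+2\varepsilon^2\varphi(x_1/\varepsilon)x_2+\varepsilon^3\psi(x_1/\varepsilon)\big)=c_0\varepsilon .$$
By comparison, $u^\varepsilon\ge\bar u+c\varepsilon(1-|x|^2)-C\varepsilon^2$.

### Part (c)

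Let $v(s,t)$ be the bounded solution of the planar equation $\mathcal P^+(D^2v)=0$ in $\{t>0\}$ with data $g_0(s)$. By periodicity and the Harnack inequality, $v$ converges exponentially to a constant $m$ as $t\to\infty$.

For $\nu\ne\pm e_d$, the half-space solutions are rotations, dilations and translations of $v$. Thus $\bar g=m$ on $\Gamma$, and the uniqueness in Section 5.4 gives $\bar u\equiv m$.

On a part of $\partial\Omega$ of measure at least $c$, we have $|g_0(x_d/\varepsilon)-m|\ge c$. Since $|Du^\varepsilon|\le C/\varepsilon$, part (c) follows.

### Part (a)

We choose $g_0$ with narrow bumps of width $\tau$, and place one bump at a pole of the ball. It produces an error of order $(\tau\varepsilon)^{\beta/2}$. The other bumps contribute at most $\tau^q\varepsilon^{\beta/2}$, where
$$q=\tfrac12+\tfrac\beta4\in(\beta/2,1).$$
Constants below are independent of the small parameter $\tau$.

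**Step 1: the data.** Take even smooth functions $\varphi_\pm$ with values in $[0,1]$. Let $\varphi_+$ be supported in $\{1<|s|<2\}$ and equal to $1$ near $\pm3/2$. Let $\varphi_-\not\equiv0$ be supported in $(-1,1)$. Put
$$g_0(s)=\sum_{n\in\mathbb Z}(\varphi_+-K\varphi_-)\Big(\frac{s-n}\tau\Big),$$
and let $v$ and $m$ be as in part (c). Then $v\le1$.

In the half-disc of radius $4$, subadditivity gives $v(\tau\,\cdot)\le w_1+Kw_2$ for two fixed solutions of $\mathcal P^+=0$. Here $w_1$ has nonnegative data, equal to $\varphi_+$ on $[-7/2,7/2]$ and to $1$ on the arc. The function $w_2$ has data $-\varphi_-$ on the diameter and $0$ on the arc.

On the semicircle of radius $3$ we have $w_1\le Ct$ and $w_2\le-ct$. Fix $K$ so that $w_1+Kw_2\le0$ there. By the maximum principle, $v\le0$ outside the half-discs of radius $3\tau$ centered at the integers. In particular, $m\le0$.

The function $v$ is also superharmonic, so it lies above the Poisson integral of $g_0$. Hence
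$$|v|\le C\tau/\min\big(1,\operatorname{dist}((s,t),\mathbb Z\times\{0\})\big).$$
By the exponential convergence and (F1), $\tilde v=v-m$ satisfies

$$|\tilde v|+t|D\tilde v|\le C\tau t^{-1}e^{-ct},\qquad|D\tilde v|\le C/\tau, \tag{6.1}$$

$$|\tilde v|+|D\tilde v|\le C\tau\quad\text{where }\operatorname{dist}(s,\mathbb Z)\ge1/8. \tag{6.2}$$

**Step 2: an approximate solution.** Let $p=-e_d$, and choose $\varepsilon$ with $1/\varepsilon+3\tau/2\in\mathbb N$. For $x=(x',x_d)\ne0$ put
$$\sigma=\frac{|x'|}{|x|},\qquad s=\frac{x_d}{\varepsilon|x|},\qquad t=\frac{\sigma\delta}\varepsilon,\qquad U=\vartheta(\sigma^2/\varepsilon)\,\tilde v(s,t),$$
and set $U(0)=0$. Here $\vartheta$ is a smooth cutoff with values in $[0,1]$, equal to $0$ on $[0,3/4]$ and to $1$ on $[5/4,\infty)$.

For $\sigma^2\le3\varepsilon/2$ we have
$$-|s|\equiv\frac{3\tau}2+\frac{\sigma^2}{2\varepsilon}(1+O(\varepsilon))\pmod1 .$$
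So $g_0(s)\ge0\ge m$ there, and therefore $U\le u^\varepsilon-m$ on $\partial\Omega$. The same formula shows that (6.2) applies when $\varepsilon/2\le\sigma^2\le3\varepsilon/2$.

The boundary data equal $1$ within distance $c\sqrt{\tau\varepsilon}$ of $p$. By the boundary Hölder estimate, $u^\varepsilon\ge1/2$ on $\Omega\cap\overline B(p,r_0)$ for some $r_0=c'\sqrt{\tau\varepsilon}$.

Normalize $\Psi=\Psi_{e_d}$ so that $\Psi\le1/3$ outside $B_{1/2}$. Let $Z=r_0^\beta\Psi(x-p)$ for $|x-p|\ge r_0/2$, and $Z=0$ otherwise. Put
$$W=U+Z,\qquad\mathcal O=\{x\in\Omega:|x-p|>r_0\}.$$
Then $W\le u^\varepsilon-m$ on $\Omega\setminus\mathcal O$. On $\partial\Omega$ we have $(x-p)\cdot e_d=|x-p|^2/2$, so

$$W-(u^\varepsilon-m)\le Z\le C(\tau\varepsilon)^{\beta/2}|x-p|^{1-\beta}. \tag{6.3}$$

**Step 3: the defect.** For $x\in\mathcal O$ put
$$r=\sqrt\varepsilon+\operatorname{dist}(x,\{\pm p\}),\qquad R=r/\sqrt\varepsilon,\qquad T=r\delta/\varepsilon .$$
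We claim that, for $0<a\le1-q$,

$$E_W(x)\le C\tau^qR^{-2}\min(1,T)^a. \tag{6.4}$$

The function $Z$ is a solution in $B_x$, so we may assume that $U\not\equiv0$ there. Fix a small $c_1>0$.

If $\delta\ge c_1r$, then $T\ge c_1$, and $t\ge cR$ wherever $U\ne0$ in $B_x$. So $|U|\le C\tau e^{-cR}$, which gives (6.4).

Now let $\delta<c_1r$. On $B_x$ we then have $\sigma\approx r$ and $t\approx T$, and $\sigma$ varies by a factor $1+O(c_1)$. If $B_x$ meets $\{\sigma^2\le5\varepsilon/4\}$, then $R\approx1$, $T\le C$, and (6.2) applies throughout $B_x$. Thus $\operatorname{osc}_{B_x}U\le C\tau T$, which gives (6.4).

In the remaining case $\vartheta=1$ on $B_x$. Let $\nu=-x/|x|$, and let $e$ be the normalized projection of $e_d$ onto $\nu^\perp$. On $B_x$,
$$Ds=\frac{\sigma(x)}\varepsilon e+O(\delta/\varepsilon),\qquad Dt=\frac{\sigma(x)}\varepsilon\nu+O(\delta/\varepsilon).$$
Replace $(s,t)$ by the affine map with these leading gradients and the same value at $x$. Composing it with $\tilde v$ gives an exact solution $w$. The arguments change by $O(\delta^2/\varepsilon)=O(T^2R^{-2})$, so (6.1) gives
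$$|U-w|\le CR^{-2}\min(\tau,T^2/\tau)\le C\tau^{1-a}R^{-2}\min(1,T)^a.$$

We can approximate $w+Z$ either by the solution $Z$, or by $w$ plus the tangent plane of $Z$ at $x$. The respective errors are at most
$$C\tau T^{-1}e^{-cT}\qquad\text{and}\qquad C\tau^{\beta/2}(\delta/r)^2=C\tau^{\beta/2}T^2R^{-4}.$$
The smaller is at most their geometric mean, $C\tau^qR^{-2}T^{1/2}e^{-cT/2}$. This proves (6.4).

**Step 4: comparison.** Choose $\iota\in(0,1)$ with $b'=(1+\iota)\beta<2$, and take $a\le\min(1-q,1-b'/2)$. Since $T=R\delta/\sqrt\varepsilon$ and $\delta/\sqrt\varepsilon\le R$, (6.4) implies
$$E_W\le C\tau^qR^{-b'}k(\delta/\sqrt\varepsilon).$$

With $z=(x-p)/\sqrt\varepsilon+e_d$, put
$$\Phi_p=\Psi(z)-\Psi(z)^{1+\iota}+c_2|z|^{-b'}\zeta_{\sqrt\varepsilon}.$$
The function $t-t^{1+\iota}$ is increasing and concave on $[0,1/3]$. By (2.1), the first two terms contribute at most $-c\varepsilon^{-1}|z|^{-b'-2}$ to $\mathcal P^+(D^2\Phi_p)$. By (2.2) and Young's inequality, the last term contributes at most
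$$c_2\big(C\varepsilon^{-1}|z|^{-b'-2}-c|z|^{-b'}k(\delta/\sqrt\varepsilon)\delta^{-2}\big).$$
For small $c_2$ we conclude that
$$0\le\Phi_p\le C|z|^{-\beta},\qquad\mathcal P^+(D^2\Phi_p)\le-c|z|^{-b'}k(\delta/\sqrt\varepsilon)\,\delta^{-2}.$$

Define $\Phi_{-p}$ by reflection, and choose $b$ with $\max(0,\beta-1)<b<\beta$. By (6.3), Lemma 2.2 applies to $u=u^\varepsilon-m$ with
$$\Phi=C\tau^q(\Phi_p+\Phi_{-p})+C(\tau\varepsilon)^{\beta/2}\Psi_{e_d,b}(x-p).$$
Hence $u^\varepsilon-m\ge U+Z-\Phi$ in $\mathcal O$. On the ball $B=B(p+r_1e_d,r_1/2)$, for small $\varepsilon$, this gives
$$u^\varepsilon-\bar u\ge\varepsilon^{\beta/2}\Big(\tau^{\beta/2}\big(cr_1^{-\beta}-Cr_1^{-b}\big)-C\tau^qr_1^{-\beta}\Big)-Ce^{-cr_1/\sqrt\varepsilon}.$$
Since $b<\beta$ and $q>\beta/2$, the bracket is positive if we fix first $r_1$ and then $\tau$ small. This proves (a). ∎
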